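\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{comments}[theorem]{Comments}
\newtheorem*{remark*}{Remark}
\theoremstyle{definition}
\newtheorem*{assumption*}{Assumption}
\newtheorem*{definition*}{Definition}
\newcommand{\D}[1]{\mathbb{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eul}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ord}{\mathrm{O}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
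\allowdisplaybreaks

\begin{document}
\title[NLS with noisy background: the Rayleigh law]{The focusing NLS equation with noisy plane wave background: the Rayleigh law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Plane waves of the focusing nonlinear Schr\"odinger equation are unstable. Simulations by Agafontsev and Zakharov indicate that weak noise drives them to a turbulent state whose amplitude obeys the Rayleigh law. We prove this law for long-time averages on a large circle. For almost every realization of the noise, the values of the solution at a fixed point have a limiting distribution in time. When the period tends to infinity and then the noise tends to zero, this distribution converges to the complex Gaussian, together with all its moments. The result comes from an exact determinant formula for the moments of the intensity. The same formula gives all limiting moments for noise of any fixed strength, also on step-like oscillating backgrounds, in terms of the Lyapunov exponent of the initial data.
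\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper is about solutions of the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{eq:nls}
\ii q_t+q_{xx}+2\abs{q}^2q=0
\end{equation}
which start from a plane wave perturbed by a small extended noise,
\begin{equation}\label{eq:data}
q(x,0)=A+\epsilon v(x),\qquad A>0,\quad 0<\epsilon\ll1.
\end{equation}
The plane wave is modulationally unstable, and the question is what it turns into.

If the perturbation is localized, the Riemann--Hilbert method gives a precise answer. Biondini and Mantzavinos \cite{BM17} showed that an expanding wedge is filled by a modulated elliptic wave. For data joining two plane waves $A_j\eul^{\ii\phi_j}\eul^{-2\ii B_jx}$, Boutet de Monvel, Lenells and Shepelsky \cites{BLS21,BLS22,BLS20} found sectors of genus up to $3$ and analyzed a transition zone between two such sectors. In these works the data are exact plane waves outside a compact set, or converge to plane waves exponentially fast. The instability is then triggered from one place, and each ray $x=\xi t$ sees finitely many phases.

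Noise triggers the instability everywhere. The number of excited phases is proportional to the length of the system, and the natural questions are statistical. This is the basic example of integrable turbulence \cite{Za09}. Agafontsev and Zakharov \cite{AZ15} simulated \eqref{eq:nls}--\eqref{eq:data} on a large circle. They found that the field settles into a strongly nonlinear stationary state, in which nevertheless
\begin{equation}\label{eq:rayleigh}
\operatorname{Prob}\{\abs{q}^2>I\}=\eul^{-I/A^2}.
\end{equation}
This is the Rayleigh law of linear random waves. Its tail gives the frequency of rogue waves. Experiments in optical fibers are reported in \cite{KARS19}.

The stationary state was reproduced numerically by a bound state soliton gas in \cite{Ge19}. The value $2A^4$ of the fourth moment was derived in \cite{Co24} from the spectral theory of soliton gases \cite{ET20}, and intensity distributions are studied in that framework in \cite{CE26}. These works take the soliton gas description as their starting point. For the defocusing equation, moments of the intensity were obtained from the quantum Bose gas in \cite{De20}. On the rigorous side, there are limit theorems for random sets of solitons \cite{GGMN}, global existence for smooth bounded data on the line \cite{KWXZ}, and a hydrodynamic limit for the Toda lattice \cite{AN26}. We know of no earlier proof of \eqref{eq:rayleigh}.

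We prove \eqref{eq:rayleigh} for time averages of the periodic problem. The law is not due to a central limit theorem, and the field is not a Gaussian process (see Comments~\ref{comms}). It comes from an algebraic identity. The powers of $\Re q$ are combinations of minors of a matrix of conserved densities and currents, and averaging commutes with taking these minors. For weak noise the averaged matrix is made of the Grunsky coefficients of $\sqrt{k^2+A^2}$, and the minors add up to Wick's formula.

Several ideas are borrowed. The generating function of densities and currents is of the type used in Whitham theory \cite{FFM80}. For $2\times2$ minors the factorization of averages is Zamolodchikov's $T\bar T$ argument \cite{Za04}. Determinant formulas for averages over finite-gap tori appear in Smirnov's work \cite{Sm98}, and the same algebraic property defines the Giambelli compatible processes of \cite{BOS06}. The positivity of the Lyapunov exponent is proved by Furstenberg's method \cite{Fu63}. We also use the action-angle variables of \cites{KT20,KLTZ09}, and a transversality argument close to that of \cite{KLT14}.

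\subsection{The noise}

We work on $\D{T}_\ell=\D{R}/\ell\D{Z}$, where $\ell\geq3$ is an integer. The noise is the moving average
\begin{equation}\label{eq:noise}
v_\ell(x)=\sum_{n\in\D{Z}/\ell\D{Z}}v^{(n)}(x-n),\qquad v^{(n)}=\sum_{j\geq1}\xi_{n,j}\varphi_j.
\end{equation}
We write $v_\infty$ for the same sum taken over $n\in\D{Z}$.

\begin{assumption*}
The nonzero functions $\varphi_j\in C_c^\infty(-1,1)$ span a dense subspace of $H_0^1(-1,1)$, and $\sum_j\norm{\varphi_j}_{C^s}<\infty$ for every $s$. The complex random variables $\xi_{n,j}$ are independent. Their common law is absolutely continuous, rotation invariant and compactly supported.
\end{assumption*}

Thus the noise is smooth and bounded, has a finite correlation length, and excites every mode.

\begin{remark*}
Our limits are taken in the following order: first $t\to\infty$ in the sense of time averages, then $\ell\to\infty$, then $\epsilon\to0$. We do not treat the problem on the whole line, where the first two limits are exchanged, and we obtain no rate of convergence. For fixed $\ell$ and $\epsilon\to0$ the dynamics is of a different, recurrent kind \cite{GS18}.
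\end{remark*}

\subsection{Organization of the paper}

Section~\ref{sec:main} contains the results, and Section~\ref{sec:prelim} recalls the NLS hierarchy. The determinant formula is proved in Section~\ref{sec:det}. In Section~\ref{sec:g} its entries are identified with the expansion coefficients of a sequence of $g$-functions, and we let the period tend to infinity. Section~\ref{sec:random} shows that random data almost surely satisfy the hypotheses needed for this. The weak noise limit is computed in Section~\ref{sec:final}. An appendix collects two facts from potential theory.

\section{Main result}\label{sec:main}

\begin{theorem}[Rayleigh law]\label{thm:main}
Let $q$ be the solution of \eqref{eq:nls} on $\D{T}_\ell$ with $q(x,0)=A+\epsilon v_\ell(x)$, where $A,\epsilon>0$.
\begin{enumerate}[\rm(a)]
\item Almost surely there is a probability measure $\mu_{\ell,\epsilon}$ on $\D{C}$ such that, for every $x$ and every continuous $f\colon\D{C}\to\D{R}$,
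\[
\lim_{T\to\infty}\frac1T\int_0^Tf(q(x,t))\,\dd t=\int f\,\dd\mu_{\ell,\epsilon}.
\]
\item For every continuous $f$ of at most polynomial growth and every $\delta>0$,
\[
\lim_{\epsilon\to0}\ \limsup_{\ell\to\infty}\ \D{P}\left(\Bigl\lvert\int f\,\dd\mu_{\ell,\epsilon}-\frac{1}{\pi A^2}\int_{\D{C}}f(z)\,\eul^{-\abs{z}^2/A^2}\dd^2z\Bigr\rvert>\delta\right)=0.
\]
\end{enumerate}
\end{theorem}

Approximating an indicator function from above and below, we get the following.

\begin{corollary}
In the sense of part \textup{(b)}, the upper and lower densities of the set $\{t>0:\abs{q(x,t)}^2>I\}$ both tend to $\eul^{-I/A^2}$, and the time average of $\abs{q(x,t)}^{2r}$ tends to $r!\,A^{2r}$ for every integer $r\geq1$.
\end{corollary}

Theorem~\ref{thm:main} is deduced from a deterministic result, which needs some definitions. For an $\ell$-periodic $q$, let $M(k)$ be the monodromy matrix of the Zakharov--Shabat system
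\begin{equation}\label{eq:zs}
\psi_x=U\psi,\qquad U=-\ii k\sigma_3+Q,\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.
\end{equation}
Let $\gamma_\ell(k)$ be $\ell^{-1}$ times the logarithm of the spectral radius of $M(k)$. This function is conserved by \eqref{eq:nls}.

\begin{definition*}
Let $q_0\in C^\infty(\D{T}_\ell)$, and let $\C{T}$ be the closure in $C^\infty(\D{T}_\ell)$ of its trajectory under \eqref{eq:nls}. We call $q_0$ \emph{ergodic} if $\C{T}$ is compact, carries only one probability measure invariant under \eqref{eq:nls}, and the equations of the NLS hierarchy generate commuting continuous flows on $\C{T}$. Integration against this measure is denoted by $\av{\,\cdot\,}$.
\end{definition*}

For ergodic data, the time averages of a continuous function $F$ on $\C{T}$ converge uniformly to $\av{F}$. By uniqueness, the measure is invariant under the whole hierarchy, in particular under translations and phase rotations.

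For an infinite matrix $W=(W_{mn})_{m,n\geq0}$ and $r\geq1$, set
\begin{equation}\label{eq:P}
\C{P}_r(W)\coloneqq\frac{(-4)^r}{\binom{2r}{r}}\,\bigl[k_1^{-1}\cdots k_{2r}^{-1}\bigr]\,\frac{\det\bigl(k_i^n+\sum_{m\geq0}W_{mn}k_i^{-m-1}\bigr)}{\det(k_i^n)}.
\end{equation}
Here $1\leq i\leq2r$ and $0\leq n\leq 2r-1$, and the square bracket extracts a coefficient. The quotient is a formal series of Schur polynomials in the $k_i^{-1}$, so $\C{P}_r$ is a polynomial in finitely many entries of $W$. Finally, let $\C{D}$ be the space of functions on the upper half-plane $\D{C}^+$ that are locally differences of bounded subharmonic functions.

\begin{theorem}[Moments in the large period limit]\label{thm:moments}
Consider a sequence of ergodic data with periods $\ell\to\infty$ which is bounded in $C^s$ for every $s$. Suppose that $\gamma_\ell\to\gamma$ in $L^1_{\mathrm{loc}}(\D{C}^+)$, where $\gamma$ is subharmonic and bounded away from zero on compact subsets of $\D{C}^+$. Then for each $m\geq0$ the problem
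\begin{equation}\label{eq:bvp}
\Delta u_m=\frac{u_m}{\gamma}\,\Delta\gamma\ \text{ in }\D{C}^+,\qquad u_m(k)-\Im k^m\to0\ \text{ as }k\to\D{R}\cup\{\infty\},
\end{equation}
has a unique solution in $\C{D}$. It has an asymptotic expansion with real coefficients,
\begin{equation}\label{eq:W}
u_m(k)\sim\Im\Bigl(k^m-\sum_{n\geq0}W_{mn}k^{-n-1}\Bigr),\qquad k\to\infty,\quad\Im k\geq\abs{\Re k},
\end{equation}
and
\[
\lim_{\ell\to\infty}\av{\abs{q}^{2r}}=\C{P}_r(W),\qquad r=1,2,\dots
\]
\end{theorem}

The hypotheses hold for noisy step-like backgrounds. Fix $\theta\in(0,1)$, $C_0>0$ and two plane waves $p_j(x)=A_j\eul^{\ii\phi_j}\eul^{-2\ii B_jx}$, which may coincide. Let $p_\ell\in C^\infty(\D{T}_\ell)$ be bounded in every $C^s$ uniformly in $\ell$, and satisfy
\begin{equation}\label{eq:step}
p_\ell(x)=\begin{cases}p_1(x),&-\theta\ell+C_0\leq x\leq-C_0,\\ p_2(x),&C_0\leq x\leq(1-\theta)\ell-C_0.\end{cases}
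\end{equation}

\begin{theorem}[Random data]\label{thm:random}
Let $\epsilon>0$ and $q_0=p_\ell+\epsilon v_\ell$. Then $q_0$ is almost surely ergodic. Let $\gamma^{(j)}$ be the Lyapunov exponent of \eqref{eq:zs} with the potential $p_j+\epsilon v_\infty$. It is subharmonic and bounded away from zero on compact subsets of $\D{C}^+$, and
\[
\gamma_\ell\to\gamma\coloneqq\theta\gamma^{(1)}+(1-\theta)\gamma^{(2)}\quad\text{in }L^1_{\mathrm{loc}}(\D{C}^+),\text{ in probability.}
\]
Consequently, the time average of $\abs{q(x,t)}^{2r}$ converges in probability, as $\ell\to\infty$, to the number $\C{P}_r(W)$ determined by $\gamma$ through \eqref{eq:bvp} and \eqref{eq:W}.
\end{theorem}

\begin{comments}\label{comms}
\leavevmode
\begin{enumerate}[\textbullet]
\item We have $u_0=0$ and $u_1=\gamma$. The first two moments are
\[
\C{P}_1=-2W_{10},\qquad \C{P}_2=\tfrac83\,(W_{30}-3W_{21}+3W_{12}).
\]
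For $m=2$, problem \eqref{eq:bvp} is the differential form of the equation of state of a soliton gas \cite{ET20}, with density of states $\Delta\gamma/2\pi$ and effective velocity $-2u_2/\gamma$.
\item In the limit of Theorem~\ref{thm:main}, conservation of energy and $\av{\abs{q}^4}\to2A^4$ give $\av{\abs{q_x}^2}\to A^4$. So the potential energy is twice the kinetic energy in absolute value, as observed in \cite{AZ15}.
\item The limiting field is not a Gaussian process. Put $\varrho=\abs{q}^2$, $J=2\Im(\bar qq_x)$ and $\Pi=4\abs{q_x}^2-2\varrho^2-\varrho_{xx}$, so that $\varrho_t+J_x=0$ and $J_t+\Pi_x=0$. Lemma~\ref{lem:factor} below gives
\[
2\av{\varrho_x^2}-2\av{\varrho^3}=\av{\varrho\Pi-J^2}=\av{\varrho}\av{\Pi}-\av{J}^2\to0.
\]
Hence $\av{\varrho_x^2}\to6A^6$. A stationary circular Gaussian process with the same second moments would give $2A^6$.
\end{enumerate}
\end{comments}

\section{Preliminaries}\label{sec:prelim}

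\subsection{Notations}

We write $k=\lambda+\ii\eta$. For a matrix $V$, $\norm{V}$ is the operator norm and $\Re V=(V+V^\dagger)/2$. The polynomial part of a formal Laurent series $f$ in $k^{-1}$ is $(f)_+$, and its residue is the coefficient of $k^{-1}$.

The transfer matrix of \eqref{eq:zs} from $x$ to $x'$ is $\Phi(x',x;k)$, so $M=\Phi(\ell,0;k)$. It lies in $SL_2(\D{C})$, and in $SU(2)$ for real $k$. Since $\Re U=\eta\sigma_3$, we have $0\leq\gamma_\ell\leq\eta$ in $\D{C}^+$. We put $D=\tr M$ and denote the Floquet spectrum $D^{-1}([-2,2])$ by $\Sigma$. It is a closed set of zero area. Off $\Sigma$, the matrix $M$ has exactly one eigenvalue $\rho$ with $\abs{\rho}>1$, and we set
\[
S\coloneqq\frac{2M-DI}{\rho-\rho^{-1}}.
\]
Thus $S=\pm1$ on the eigenline of $\rho^{\pm1}$.

\subsection{Set-up}

We use the following standard facts \cites{FNR83,FT87}. There is a unique formal series $\hat S=\sigma_3+\sum_{j\geq1}\hat S_jk^{-j}$ with $\hat S_x=[U,\hat S]$ and $\hat S^2=I$. The $\hat S_j$ are traceless Hermitian matrices whose entries are differential polynomials in $q$ and $\bar q$, and $\hat S_1=\ii Q$. Put
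\[
V_m\coloneqq-\ii(k^m\hat S)_+,\qquad m\geq0.
\]
The NLS hierarchy consists of commuting vector fields $\partial_m$, $m\geq 0$, for which
\begin{equation}\label{eq:hier}
\partial_m\hat S=[V_m,\hat S],\qquad\partial_nV_m-\partial_mV_n=[V_n,V_m],\qquad\partial_mM=[V_m,M].
\end{equation}
Here $\partial_0$ rotates the phase, $\partial_1=\partial_x$, and $2\partial_2$ is \eqref{eq:nls}. These vector fields are Hamiltonian, and their Hamiltonians are local functionals determined by $D$. Differential polynomials are regarded as functions of $q$ by evaluation at $x=0$.

\subsection{Behavior for large $k$}

We need the expansion of $S$ very close to the real axis, with constants that do not depend on the period.

\begin{lemma}\label{lem:large}
Let $N\geq1$, and let $\C{B}$ be a set of smooth periodic functions, of arbitrary periods, which is bounded in every $C^s$. There is $R_0$ such that
\[
\C{O}_N\coloneqq\{k:\abs{k}\geq R_0,\ \eta\geq\abs{k}^{-N}\}
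\]
does not meet $\Sigma$ for any $q\in\C{B}$. Moreover, $S\sim\hat S$ to all orders as $k\to\infty$ in $\C{O}_N$, uniformly on $\C{B}$.
\end{lemma}

\begin{proof}
The ratio $r=\psi_2/\psi_1$ satisfies $r_x=2\ii kr-\bar q-qr^2$. This equation has a formal solution $\bar q/(2\ii k)+\cdots$ whose coefficients are differential polynomials. Let $r_0$ be the sum of its first $J\geq2N+1$ terms. Then
\[
\C{R}\coloneqq r_{0x}-2\ii kr_0+\bar q+qr_0^2=\ord(k^{-J}),
\]
and a direct computation gives
\[
\Re(2\ii k-2qr_0)=-2\eta+\partial_x\ln(1+\abs{r_0}^2)+\frac{4\eta\abs{r_0}^2-2\Re(\bar r_0\C{R})}{1+\abs{r_0}^2}.
\]
The last term is at most $\eta$ in $\C{O}_N$ if $R_0$ is large. So $E(x,y)=\exp\int_y^x(2\ii k-2qr_0)$ satisfies $\abs{E(x,y)}\leq2\eul^{-\eta(x-y)}$ for $y\leq x$. The function $r=r_0+e$ solves the Riccati equation provided that
\[
e(x)=-\int_{-\infty}^xE(x,y)\,(qe^2+\C{R})(y)\,\dd y.
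\]
On periodic functions with $\norm{e}_\infty\leq C\abs{k}^{-J}/\eta$, the right-hand side is a contraction, with constant $\ord(\abs{k}^{-J}\eta^{-2})=\ord(k^{-1})$. We obtain a periodic solution $r=r_0+\ord(k^{N-J})$.

The vector $(1,r(0))^T$ is an eigenvector of $M$. Along the corresponding solution,
\[
\partial_x\ln\abs{\psi}=\eta\,\frac{1-\abs{r}^2}{1+\abs{r}^2}>0.
\]
Hence $k\notin\Sigma$ and this eigenvector belongs to $\rho$. In particular, it does not depend on $J$. The same construction for the potential $\overline{q(-x)}$ gives an eigenvector $(\tilde r(0),1)^T$ belonging to $\rho^{-1}$. Therefore $S=Y\sigma_3Y^{-1}$ with $Y=\left(\begin{smallmatrix}1&\tilde r\\ r&1\end{smallmatrix}\right)$. Replacing $r$ and $\tilde r$ by their formal series gives a series with the properties that characterize $\hat S$.
\end{proof}

\section{Averages over an invariant torus}\label{sec:det}

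In this section and the next one, $q_0$ is ergodic.

\subsection{Densities and currents}

In the basis $(1,\pm1)^T/\sqrt2$, write
\[
\hat S=\begin{pmatrix}a&b\\ *&-a\end{pmatrix},\qquad a_m=(k^ma)_+,\qquad b_m=(k^mb)_+.
\]
Since $\hat S_1=\ii Q$,
\begin{equation}\label{eq:b}
b=1-\ii(\Re q)\,k^{-1}+\ord(k^{-2}).
\end{equation}
Define differential polynomials $w_{mn}$ by
\begin{equation}\label{eq:omega}
\omega_m\coloneqq\frac{b_m}{b}=k^m-\sum_{n\geq0}w_{mn}k^{-n-1}.
\end{equation}

\begin{lemma}\label{lem:closed}
For all $m,m',n\geq0$ we have $\partial_{m'}w_{mn}=\partial_mw_{m'n}$.
\end{lemma}

\begin{proof}
The $(12)$ entries of the first two equations in \eqref{eq:hier} are
\begin{equation}\label{eq:db}
\partial_mb=-2\ii(a_mb-ab_m),\qquad\partial_{m'}b_m-\partial_mb_{m'}=-2\ii(a_{m'}b_m-a_mb_{m'}).
\end{equation}
Substituting them shows that
\[
b^2(\partial_{m'}\omega_m-\partial_m\omega_{m'})=b\,(\partial_{m'}b_m-\partial_mb_{m'})-b_m\partial_{m'}b+b_{m'}\partial_mb=0.\qedhere
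\]
\end{proof}

\subsection{Factorization of averages}

Call a function on $\C{T}$ smooth if all its iterated derivatives along the flows exist and are continuous. Let $\C{A}$ be a set of indices containing $2$. A family $(f_m)_{m\in\C{A}}$ of smooth functions is \emph{closed} if $\partial_{m'}f_m=\partial_mf_{m'}$ for all $m,m'\in\C{A}$.

\begin{lemma}\label{lem:factor}
If $f^{(1)},\dots,f^{(N)}$ are closed families and $m_1,\dots,m_N\in\C{A}$, then
\[
\bigl\langle\det\bigl(f^{(j)}_{m_i}\bigr)\bigr\rangle=\det\bigl(\av{f^{(j)}_{m_i}}\bigr).
\]
\end{lemma}

\begin{proof}
Let $c_1,\dots,c_N$ be the cofactors of the first column. Since the other columns are closed, the terms of $\sum_i\partial_{m_i}c_i$ cancel in pairs. By invariance of the measure, $\av{\sum_ic_i\,\partial_{m_i}g}=0$ for every smooth $g$. So the left-hand side does not change if $f_m^{(1)}$ is replaced by $f_m^{(1)}+\partial_mg$.

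Let $\phi^t$ be the flow of $\partial_2$, and take $g=\int_0^T(1-t/T)\,f_2^{(1)}\circ\phi^t\,\dd t$. Using $\partial_mf_2^{(1)}=\partial_2f_m^{(1)}$ and integrating by parts, we get
\[
f_m^{(1)}+\partial_mg=\frac1T\int_0^Tf_m^{(1)}\circ\phi^t\,\dd t.
\]
This tends uniformly to $\av{f_m^{(1)}}$ as $T\to\infty$. Thus the first column may be replaced by its average. A constant family is closed, so the other columns can be treated in turn.
\end{proof}

\subsection{The determinant formula}

\begin{theorem}\label{thm:det}
For every ergodic $q_0$ and every $r\geq1$,
\[
\av{\abs{q}^{2r}}=\C{P}_r\bigl((\av{w_{mn}})_{m,n\geq0}\bigr).
\]
\end{theorem}

\begin{proof}
Put $\omega_n^*\coloneqq b\cdot(k^n/b)_+=k^n+\ord(k^{-1})$. The product $\omega_m\omega_n^*=b_m\,(k^n/b)_+$ is a polynomial, so its residue vanishes. By \eqref{eq:omega}, this means that
\[
\omega_n^*=k^n+\sum_{m\geq0}w_{mn}k^{-m-1}.
\]
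The polynomial $(k^n/b)_+$ is monic of degree $n$. Column operations therefore give, with $1\leq i\leq N$ and $0\leq n\leq N-1$,
\[
b(k_1)\cdots b(k_N)\,\det(k_i^n)=\det\Bigl(k_i^n+\sum_{m\geq0}w_{mn}k_i^{-m-1}\Bigr).
\]
On the right, the coefficient of each monomial in $k_1,\dots,k_N$ is either a constant or, up to sign, a minor of $(w_{mn})$. By Lemmas~\ref{lem:closed} and~\ref{lem:factor},
\begin{equation}\label{eq:prodb}
\av{b(k_1)\cdots b(k_N)}=\frac{\det\bigl(k_i^n+\sum_m\av{w_{mn}}k_i^{-m-1}\bigr)}{\det(k_i^n)}.
\end{equation}
Take $N=2r$ and compare the coefficients of $k_1^{-1}\cdots k_N^{-1}$. By \eqref{eq:b}, the left-hand side gives $(-1)^r\av{(\Re q)^{2r}}$. By phase invariance, this equals $(-4)^{-r}\binom{2r}{r}\av{\abs{q}^{2r}}$.
\end{proof}

\section{The $g$-functions}\label{sec:g}

\subsection{Growth rates}

The function $D$, and hence $\Sigma$ and $\rho$, is the same for all $q\in\C{T}$. For $k\in\D{C}^+\setminus\Sigma$, let $e=e(q,k)$ be a unit eigenvector of $M$ belonging to $\rho$, and define
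\begin{equation}\label{eq:uml}
u_m^\ell(k)\coloneqq\av{e^\dagger(\Re V_m)\,e}.
\end{equation}
This is the mean growth rate of the Floquet solution along the $m$th flow. It plays the role of the imaginary part of a $g$-function.

\begin{lemma}\label{lem:growth}
\leavevmode
\begin{enumerate}[\rm(a)]
\item $u_m^\ell$ is harmonic in $\D{C}^+\setminus\Sigma$, $u_0^\ell=0$, and $u_1^\ell=\gamma_\ell$. For every real $c$, the function $\abs{u_m^\ell-c\gamma_\ell}$ extends to a subharmonic function on $\D{C}^+$.
\item $\abs{u_m^\ell}\leq C\eta(1+\abs{k})^{m-1}$, where $C$ depends on $m$ and $\C{T}$.
\item For every $N$, $u_m^\ell\sim\Im\bigl(k^m-\sum_n\av{w_{mn}}k^{-n-1}\bigr)$ as $k\to\infty$ with $\eta\geq\abs{k}^{-N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Re V_m=\sum_{j<m}\Im(k^{m-j})\hat S_j$, where $\hat S_0=\sigma_3$. This gives (b) and $u_0^\ell=0$.

Near a point where $D^2\neq4$, let $\rho$ be either analytic branch of the eigenvalues of $M$, and let $P(q,k)$ be its spectral projection. Define $u_m(k,\rho)$ by \eqref{eq:uml}. Let $\Psi(t)$ be the fundamental solution of $\Psi_t=V_m\Psi$ along the $m$th flow starting at $q$. By \eqref{eq:hier}, $\Psi(t)$ maps eigenlines of $M$ to eigenlines with the same eigenvalue. Hence $\av{\ln\abs{\Psi(t)e}}=t\,u_m(k,\rho)$. Since $\norm{\Psi P}=\abs{\Psi e}\,\norm{P}$, and $\norm{P}\geq1$ is bounded on $\C{T}$ locally uniformly in $k$,
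\[
u_m(k,\rho)=\lim_{t\to\infty}t^{-1}\av{\ln\norm{\Psi(t)P}}
\]
locally uniformly. So $u_m(k,\rho)$ is subharmonic in $k$.

Moreover, $\det\Psi=1$ and the angle between the two eigenlines is bounded below on $\C{T}$. Therefore $u_m(k,\rho^{-1})=-u_m(k,\rho)$, and both functions are harmonic. For $m=1$ we have $\Psi(\ell)=M$, so $u_1(k,\rho)=\ell^{-1}\ln\abs{\rho}$. It follows that $\abs{u_m-cu_1}$ does not depend on the branch and is subharmonic where $D^2\neq4$. It is locally bounded, so the isolated zeros of $D^2-4$ are removable. This proves (a).

For (c), apply Lemma~\ref{lem:large} to $\C{T}$, and let $a$ and $b$ now denote the entries of the matrix $S$ itself. They satisfy the first equation in \eqref{eq:db}, and $a\to0$, $b\to1$ uniformly on $\C{T}$. Let $\psi=\Psi(t)e$ have components $\psi_\pm$ in the basis $(1,\pm1)^T/\sqrt2$. From $S\psi=\psi$ we get $\psi_-=(1-a)\psi_+/b$. Thus $\abs{\psi_+}$ and $\abs{\psi}$ are comparable, and
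\[
\partial_m\ln\psi_+=-\ii\Bigl(a_m+b_m\frac{1-a}{b}\Bigr)=-\ii\,\frac{b_m}{b}+\frac12\,\partial_m\ln b.
\]
Averaging the real part gives $u_m^\ell=\Im\av{b_m/b}$. Now expand $b$ and use \eqref{eq:omega}.
\end{proof}

\subsection{Estimates uniform in the period}

The constants in Lemma~\ref{lem:growth} depend on the size of $q$ on all of $\C{T}$, and we have no bound on this size that is uniform in $\ell$. We obtain uniform estimates from the location of $\Sigma$ instead. Call a constant \emph{admissible} if it depends only on the indices involved and on bounds for the $C^s$ norms of $q_0$. Let
\[
\eta_{N,R}(\lambda)\coloneqq R\,(1+\lambda^2/R^2)^{-N},\qquad\Omega_{N,R}\coloneqq\{k:\eta>\eta_{N,R}(\lambda)\}.
\]
The infima of $\abs{k}$ and of $\eta\abs{k}^{2N}$ over $\Omega_{N,R}$ tend to infinity with $R$. By Lemma~\ref{lem:large} applied to $q_0$, for every $N$ there is an admissible $R\geq1$ such that $\Omega_{N,R}\cap\Sigma=\emptyset$.

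\begin{lemma}\label{lem:apriori}
With an admissible constant $C$,
\begin{equation}\label{eq:apriori}
\abs{u_m^\ell(k)-\Im k^m}\leq C\min\bigl\{\eta(1+\abs{k})^{2m},\,(1+\abs{k})^{-1}\bigr\},\qquad k\in\D{C}^+\setminus\Sigma.
\end{equation}
\end{lemma}

\begin{proof}
We may suppose $m\geq1$. Take $\Omega=\Omega_{m+1,R}$ disjoint from $\Sigma$. Replacing $u_m^\ell(k)$ by $u(k)=R^{-m}u_m^\ell(Rk)$, we may assume that $R=1$. Consider the harmonic functions
\[
\beta_0=\frac{\eta}{16}+\delta\,\Im k^{2m+1},\qquad\beta_1=\frac{\eta+1}{\lambda^2+(\eta+1)^2}.
\]
If $\delta=\delta(m)>0$ is small, then in the strip $0<\eta\leq8$
\[
\frac{\eta}{32}+\delta\eta\lambda^{2m}\leq\beta_0\leq\frac{\eta}{8}(1+\lambda^2)^m.
\]
On $\D{C}^+\setminus\Omega$ this gives $\beta_0\leq\frac{1}{8(1+\lambda^2)}\leq\frac12\beta_1$. On the line $\eta=8$ it gives $\beta_1\leq\frac19\leq\frac12\beta_0$. Choose $K=K(m)$ such that $\abs{\Im k^m}<\frac12K\beta_0$ in the strip. Set
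\[
f_0=\abs{u}-K\beta_0,\qquad f_1=\abs{u-\Im k^m}-K\beta_1.
\]
By Lemma~\ref{lem:growth}\,(a), $f_0$ is subharmonic in $\D{C}^+$ and $f_1$ is subharmonic in $\Omega$. By the choice of $K$, we have $f_0>f_1$ in the part of $\Omega$ near $\partial\Omega$, and $f_1>f_0$ near the line $\eta=8$. Hence
\[
f\coloneqq\begin{cases}f_0&\text{in }\D{C}^+\setminus\Omega,\\ \max(f_0,f_1)&\text{in }\Omega\cap\{\eta<8\},\\ f_1&\text{for }\eta\geq8\end{cases}
\]
is subharmonic in $\D{C}^+$.

By Lemma~\ref{lem:growth}\,(b), $u\to0$ as $k$ tends to $\D{R}\cup\{\infty\}$ outside $\Omega$. By Lemma~\ref{lem:growth}\,(c), $u-\Im k^m\to0$ as $k\to\infty$ in $\Omega$. Also $f_0\leq\abs{u-\Im k^m}$ in the strip. So $\limsup f\leq0$ on the whole boundary, and $f\leq0$. Thus $\abs{u}\leq K\beta_0$ in the strip and $\abs{u-\Im k^m}\leq K\beta_1$ in $\Omega$. Together with $\beta_0\leq\beta_1$ outside $\Omega$, this gives \eqref{eq:apriori}.
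\end{proof}

\begin{lemma}\label{lem:expansion}
The numbers $\av{w_{mn}}$ are real and bounded by admissible constants. For every $J\geq1$ there are admissible $C$ and $R'$ such that
\begin{equation}\label{eq:uniform}
\Bigl\lvert u_m^\ell(k)-\Im\Bigl(k^m-\sum_{n<J}\av{w_{mn}}k^{-n-1}\Bigr)\Bigr\rvert\leq\frac{C}{\abs{k}^{J+1}},\qquad\abs{k}\geq R',\quad\eta\geq\abs{\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
Take $N=m+J+1$ and an admissible $R$ such that $h\coloneqq u_m^\ell-\Im k^m$ is harmonic in $\Omega_{N,R}$. Let $\chi=\chi_0(\eta/\eta_{N,R}(\lambda))$, where $\chi_0$ is smooth, vanishes on $(-\infty,2]$ and equals $1$ on $[3,\infty)$. Then $F\coloneqq\Delta(\chi h)$ is supported in the layer $2\leq\eta/\eta_{N,R}\leq3$.

In this layer the derivatives of $\chi$ of order $j\leq 2$ are $\ord(\eta^{-j})$, and $h$ is harmonic in discs of radius $c\eta$. By \eqref{eq:apriori} and the interior gradient estimate, $\abs{F}\leq C\eta^{-1}(1+\abs{k})^{2m}$. Hence
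\begin{equation}\label{eq:Fint}
\int\eta\,(1+\abs{k})^J\abs{F}\,\dd^2k\leq C\int(1+\abs{\lambda})^{J+2m-2N}\dd\lambda\leq C.
\end{equation}
Since $\chi h\to0$ at $\D{R}\cup\{\infty\}$, it is the Green potential of its Laplacian:
\[
(\chi h)(k)=-\frac{1}{2\pi}\int G(k,\zeta)F(\zeta)\,\dd^2\zeta,\qquad G(k,\zeta)=\ln\Bigl\lvert\frac{k-\bar\zeta}{k-\zeta}\Bigr\rvert=\Re\int_{\bar\zeta}^{\zeta}\frac{\dd s}{k-s}.
\]
Let $\abs{k}\geq8R$ and $\eta\geq\abs{\lambda}$, and let $\zeta$ lie in the layer. Then $\abs{k-s}\geq c\abs{k}$ on the segment $[\bar\zeta,\zeta]$. Expanding $1/(k-s)$ gives
\[
G(k,\zeta)=-\sum_{n<J}\frac{2\Im\zeta^{n+1}}{n+1}\,\Im k^{-n-1}+\ord\bigl(\Im\zeta\,\abs{\zeta}^J\abs{k}^{-J-1}\bigr).
\]
By \eqref{eq:Fint}, $h$ has an expansion of the form \eqref{eq:uniform} with real coefficients and admissible bounds. An asymptotic expansion in a sector is unique, so Lemma~\ref{lem:growth}\,(c) identifies the coefficients.
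\end{proof}

\subsection{The large period limit}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Suppose that $f\in\C{D}$ satisfies $\Delta f=(f/\gamma)\Delta\gamma$. By Lemma~\ref{lem:kato}\,(b), the positive parts of $f$ and $-f$ are subharmonic. Applied to the difference of two solutions of \eqref{eq:bvp}, this and the maximum principle prove uniqueness.

Fix $m$. By Lemmas~\ref{lem:growth} and~\ref{lem:apriori}, the functions $\abs{u_m^\ell\pm\gamma_\ell}$ are subharmonic and locally uniformly bounded. Every subsequence therefore has a further subsequence along which these functions and $\gamma_\ell$ converge almost everywhere. We have
\[
4u_m^\ell\gamma_\ell=\abs{u_m^\ell+\gamma_\ell}^2-\abs{u_m^\ell-\gamma_\ell}^2
\]
and $\gamma>0$. So $u_m^\ell$ converges almost everywhere, and locally boundedly, to a function $u$. For every real $c$, the function $\abs{u-c\gamma}$ coincides almost everywhere with a subharmonic function $f_c$.

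On a given disc compactly contained in $\D{C}^+$, we have $u=c\gamma-f_c$ for large $c$, because $\gamma$ is bounded away from zero. Hence $u$ has a representative in $\C{D}$, for which $f_c=\abs{u-c\gamma}$ everywhere. By Lemma~\ref{lem:kato}\,(a),
\[
\Delta u-c\Delta\gamma=\Delta f_c\geq0\ \text{ on }\{u>c\gamma\},\qquad c\Delta\gamma-\Delta u=\Delta f_c\geq0\ \text{ on }\{u<c\gamma\}.
\]
Thus $c\Delta\gamma\leq\Delta u\leq c'\Delta\gamma$ on the set $\{c<u/\gamma<c'\}$, whenever $c<c'$. This proves $\Delta u=(u/\gamma)\Delta\gamma$. The bound \eqref{eq:apriori} passes to the limit and gives the boundary condition. So $u$ solves \eqref{eq:bvp}, and by uniqueness the whole sequence converges to $u_m\coloneqq u$.

In the region of \eqref{eq:uniform} the functions are harmonic, so they converge at every point. Any limit point of the bounded coefficients $\av{w_{mn}}$, $n<J$, gives an expansion of $u_m$ with the same remainder. Hence \eqref{eq:W} holds and $\av{w_{mn}}\to W_{mn}$. Theorem~\ref{thm:det} completes the proof.
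\end{proof}

The proof also shows that $u_m$ satisfies \eqref{eq:apriori}, and \eqref{eq:uniform} with the coefficients $W_{mn}$, with the same constants.

\section{Random initial data}\label{sec:random}

This section proves Theorem~\ref{thm:random}. The real and imaginary parts of the $\xi_{n,j}$ will be called the \emph{coordinates} of the noise.

\subsection{A submersion lemma}

\begin{lemma}\label{lem:sub}
Let $q$ be continuous on $[x_0,x_1]$ and not real-analytic on $(x_0,x_1)$, and let $\Phi=\Phi(x_1,x_0;k)$. For $k\notin\D{R}$, the map $q\mapsto(\Phi,\partial_k\Phi)$ into the tangent bundle of $SL_2(\D{C})$ has a surjective real differential at $q$. For $k\in\D{R}$, the same is true of the map $q\mapsto\Phi\in SU(2)$. In both cases the variations may be restricted to finitely many directions from any family whose real span is dense in $L^2$.
\end{lemma}

\begin{proof}
The last statement follows from the others because the target is finite dimensional. Put $\Psi=\Phi(x,x_0;k)$. Then $\Phi^{-1}\delta\Phi=\Xi\coloneqq\int\Psi^{-1}\delta Q\,\Psi\,\dd x$.

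Let $k\notin\D{R}$, and suppose that $\delta q\mapsto(\Xi,\partial_k\Xi)$ is not onto. Then there are traceless matrices $C_0$, $C_1$, not both zero, such that $\Re\tr(C_0\Xi+C_1\partial_k\Xi)=0$ for all $\delta q$. Set
\[
Z_1=\Psi C_1\Psi^{-1},\qquad Z_0=\Psi C_0\Psi^{-1}+\partial_kZ_1.
\]
The condition says that $Z_0-Z_0^\dagger$ is diagonal for every $x$. We also have
\begin{equation}\label{eq:Z}
Z_{1x}=[U,Z_1],\qquad Z_{0x}=[U,Z_0]-\ii[\sigma_3,Z_1].
\end{equation}
Let $Y_j=k^jZ_0+jk^{j-1}Z_1$ and $N_j=Y_j-Y_j^\dagger$. Then
\[
N_{jx}=[Q,N_j]-\ii[\sigma_3,N_{j+1}],\qquad j\geq0.
\]
If $N_j$ is diagonal, this equation shows that $N_j=c\sigma_3$ with $c$ constant, and that the off-diagonal part of $N_{j+1}$ is $\ii cQ$. In particular, if $c=0$ then $N_{j+1}$ is diagonal too.

Now $N_0$ is diagonal. Since $k\neq\bar k$, the matrices $N_0,\dots,N_3$ determine $Z_0$ and $Z_1$ through a confluent Vandermonde system, so they do not all vanish. Hence $c\neq0$ at some step, and $Q$ is a real-linear function of $(Z_0,Z_1)$. Then \eqref{eq:Z} is a closed polynomial system of differential equations, and $q$ is real-analytic. This is a contradiction.

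For real $k$, argue in the same way with $0\neq C_0\in\mathfrak{su}(2)$ and $C_1=0$. Then $N_0=c\sigma_3$ with $c\neq0$, and $N_1=kN_0$ is diagonal. So $Q=0$, which is again a contradiction.
\end{proof}

The lemma applies almost surely to any potential that contains a full cell of noise. Indeed, $\varphi_1$ is a nonzero function with compact support. So, when all other variables are fixed, the potential is real-analytic for at most one value of the coefficient of $\varphi_1$ in that cell.

\subsection{The Lyapunov exponent}

For $p\in C[-1,1]$ and $k\in\D{C}^+$, let $T(p,k)$ be the random transfer matrix across $[-1,1]$ for the potential $p+\epsilon v^{(0)}$. By Lemma~\ref{lem:sub}, it is almost surely a submersion in some finite set of coordinates. Hence \emph{the law of $T(p,k)$ is absolutely continuous on $SL_2(\D{C})$}.

The group $SL_2(\D{C})$ acts unitarily on $L^2(\D{P}^1(\D{C}))$, with the rotation invariant probability measure $\dd e$, by
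\[
(\pi(g)f)(e)=\abs{g^{-1}e}^{-2}f(g^{-1}e),\qquad\abs{e}=1.
\]

\begin{lemma}\label{lem:cell}
Let $p$ range over a compact subset of $C[-1,1]$, and $k$ over a compact subset of $\D{C}^+$. Then
\begin{enumerate}[\rm(a)]
\item $\sup_{p,k}\norm{\D{E}\,\pi(T(p,k))}<1$;
\item $\D{P}\bigl(\abs{\tr(T(p,k)N)}\leq\delta\bigr)\to0$ as $\delta\to0$, uniformly in $p$, $k$ and the matrix $N$ with $\norm{N}=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (a) fails, there are $(p_i,k_i)\to(p,k)$ and unit vectors $f_i$, $f_i'$ such that $\D{E}\norm{\pi(T(p_i,k_i))f_i-f_i'}^2\to0$. Let $\mu$ and $\mu'$ be weak limits, along a subsequence, of $\abs{f_i}^2\dd e$ and $\abs{f_i'}^2\dd e$. Then $T(p,k)$ maps $\mu$ to $\mu'$ almost surely. So the stabilizer of $\mu$ is a closed subgroup of positive Haar measure, hence the whole group. But $SL_2(\D{C})$ preserves no probability measure on $\D{P}^1(\D{C})$.

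If (b) fails, compactness gives $p$, $k$ and $N\neq0$ such that $\tr(T(p,k)N)=0$ with positive probability. This contradicts absolute continuity.
\end{proof}

Consider the potential $p_j+\epsilon v_\infty$ on the line. A unit translation changes its law only by a constant phase, and a constant phase does not affect the norms of transfer matrices. So Kingman's theorem and the zero-one law give, for every $k$,
\[
\gamma^{(j)}(k)=\lim_{n\to\infty}n^{-1}\ln\norm{\Phi(n,0;k)}\quad\text{almost surely and in mean.}
\]
The function $\gamma^{(j)}$ is the decreasing limit of $2^{-n}\,\D{E}\ln\norm{\Phi(2^n,0;k)}$, so it is subharmonic.

Condition on the cells $v^{(i)}$ with $i$ odd. The transfer matrices across the intervals $[2i-1,2i+1]$ then become independent. Each has the law of some $T(p,k)$, with $p$ in a fixed compact set. Let $\kappa<1$ be the supremum in Lemma~\ref{lem:cell}\,(a). Since $(\pi(g)1,1)_{L^2}\geq\norm{g}^{-2}$, we get
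\[
\D{E}\norm{\Phi(2n-1,-1;k)}^{-2}\leq\kappa^n.
\]
By Jensen's inequality, $\gamma^{(j)}\geq\frac14\ln(1/\kappa)>0$ on the given compact set of $k$.

Now fix $k\in\D{C}^+$ and let $q_0=p_\ell+\epsilon v_\ell$. Cut the circle at $\pm1$ and at $n_\ell\pm1$, where $n_\ell=\lfloor(1-\theta)\ell\rfloor$. Then
\[
D=\tr(T'M_2TM_1),
\]
where $T$ and $T'$ are the transfer matrices across $[-1,1]$ and $[n_\ell-1,n_\ell+1]$, and $M_1$, $M_2$ are those across the two remaining arcs. Up to bounded factors, $M_j$ is a transfer matrix for $p_j+\epsilon v_\infty$. Hence $\ell^{-1}\ln(\norm{M_1}\norm{M_2})\to\gamma(k)$ in probability.

Only $T$ depends on $v^{(0)}$, and only $T'$ depends on $v^{(n_\ell)}$. Let $N$ be the rank one matrix formed from the leading singular vectors of $M_1$ and $M_2$, so that $\norm{M_2TM_1}\geq\abs{\tr(TN)}\,\norm{M_1}\norm{M_2}$. Apply Lemma~\ref{lem:cell}\,(b) conditionally, first to $T$ and then to $T'$. This gives
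\[
\D{P}\bigl(\abs{D}\leq\delta^2\norm{M_1}\norm{M_2}\bigr)\to0\quad\text{as }\delta\to0,\text{ uniformly in }\ell.
\]
The spectral radius of $M$ lies between $\abs{D}/2$ and $C\norm{M_1}\norm{M_2}$. So $\gamma_\ell(k)\to\gamma(k)$ in probability. Since $0\leq\gamma_\ell\leq\eta$, dominated convergence gives $\D{E}\norm{\gamma_\ell-\gamma}_{L^1(K)}\to0$ for every compact $K\subset\D{C}^+$.

\subsection{Almost sure ergodicity}

Here $\ell$ is fixed, and by scaling we normalize the period to be $1$. We say that $q$ has \emph{simple spectrum} if all zeros of $D^2-4$ are simple. We use the following result, which is due to Kappeler and Topalov \cite{KT20} in case (i), and to Kappeler, Lohrmann, Topalov and Zung \cite{KLTZ09} in case (ii).

\begin{theorem}[Action-angle variables]\label{thm:kt}
Let $p\in H^1(\D{T}_1)$, and suppose that either \textup{(i)} $p$ has simple spectrum, or \textup{(ii)} $p=0$. There is a canonical real-analytic diffeomorphism $q\mapsto(z_n)_{n\in\D{Z}}$ from an $L^2$-neighborhood of $p$ onto an open subset of $l^2(\D{Z})$ which is a union of tori $\{\abs{z_n}^2=I_n\}$. For each integer $s\geq1$, it restricts to a real-analytic diffeomorphism between the parts of these sets lying in $H^s$ and in the corresponding weighted sequence space $h^s$. The Hamiltonian $H=\int(\abs{q_x}^2-\abs{q}^4)\,\dd x$ is a real-analytic function of the actions $I_n$ alone. In case \textup{(i)}, $D$ is the same at all points of a torus. In case \textup{(ii)}, the differential of the map at $0$ is the Fourier transform.
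\end{theorem}

In such a chart, the NLS flow rotates $z_n$ with the frequency $\nu_n=\partial H/\partial I_n$, which is real-analytic on $H^1$. We shall show that the $\nu_n$ are almost surely rationally independent. The idea is to carry their nondegeneracy from $0$ to $q_0$ along a segment.

\begin{lemma}\label{lem:simple}
Almost surely, $sq_0$ has simple spectrum for all $s\in(0,1]$.
\end{lemma}

\begin{proof}
At a nonreal multiple zero of $D^2-4$ we have $\tr M=\pm2$ and $\tr\partial_kM=0$. These conditions define a finite union of real submanifolds of codimension at least $4$ in the tangent bundle of $SL_2(\D{C})$. At a real zero we have $M=\pm I$, which has codimension $3$ in $SU(2)$.

Choose $d$ coordinates $\xi\in\D{R}^d$ and freeze the others. Consider the triples $(\xi,s,k)$ such that $k$ is a multiple zero for $sq_0$, and the map of Lemma~\ref{lem:sub} is a submersion in $\xi$. They form a countable union of manifolds of dimension at most $d+1+2-4=d-1$ for nonreal $k$, and at most $d+1+1-3=d-1$ for real $k$. The projection of this set to $\D{R}^d$ is Lebesgue null.

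Almost surely $q_0$ is not real-analytic, and then neither is $sq_0$. By Lemma~\ref{lem:sub}, every multiple zero is then accounted for by one of the countably many choices of coordinates. Fubini's theorem completes the proof.
\end{proof}

Consider an open ball of $H^1$ contained in a chart. Call it \emph{good} if no function $\sum c_n\nu_n$, with $c\neq0$ a finitely supported integer sequence, vanishes identically on it.

\begin{lemma}\label{lem:good}
A small ball around $0$ is good. A ball in any chart which meets a good ball is good.
\end{lemma}

\begin{proof}
The chart at $0$ is canonical and tangent to the Fourier transform. So the quartic part of $H$ is the average of $-\int\abs{q}^4$ over the phases of the Fourier coefficients, as in \cite{KP96}. Thus
\[
H=\sum(2\pi n)^2I_n-2\Bigl(\sum I_n\Bigr)^2+\sum I_n^2+\cdots.
\]
If $\sum c_n\nu_n\equiv0$, differentiation in $I_j$ at $0$ gives $c_j=2\sum c_n$ for every $j$. Since $c$ has finite support, $c=0$.

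Let $B$ be a good ball with coordinates $z_n$. Let $B'$ be a ball with coordinates $z_n'$ which meets $B$, and suppose that $\sum c_n\nu_n'\equiv0$ on $B'$. By analyticity and Baire's theorem, there is $q\in B\cap B'$ at which the $\nu_n$ are rationally independent and all the $z_n$ and $z_n'$ are nonzero. The trajectory of $q$ is dense in its $z$-torus, which is therefore contained in its $z'$-torus.

The functions $I_j'$ and $F=\prod(z_n')^{c_n}$ are constant on the trajectory, hence on the $z$-torus. So their gradients at $q$ are radial in every $z_n$-plane, and their Poisson bracket at $q$ vanishes. But this bracket equals $\pm\ii c_jF(q)$. Hence $c=0$.
\end{proof}

By Lemma~\ref{lem:simple}, the segment from $0$ to $q_0$ is almost surely covered by finitely many balls lying in charts. By Lemma~\ref{lem:good}, they are all good. So $q_0$ almost surely lies in a good ball of a chart of type (i). Since $H^1$ is separable, the union of all such balls is covered by countably many of them.

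Let $B$ be one of these, and let $F=\sum c_n\nu_n$ with $c\neq0$. The directions of the coordinates of the noise span a dense subspace of $H^1$. So at each point of $B$, some iterated derivative of $F$ along these directions is nonzero. Thus the zero set of $F$ is covered by countably many sets of the form $\{\partial^\alpha F=0,\ \partial_e\partial^\alpha F\neq0\}$. Such a set meets each line parallel to the direction $e$ in a countable set, so it has probability zero. We conclude that the frequencies of $q_0$ are almost surely rationally independent.

Since $q_0$ is smooth, its torus is compact in every $h^s$. By the Kronecker--Weyl theorem, the trajectory is dense in this torus, and Haar measure is the only invariant probability measure. The Hamiltonians of the hierarchy are determined by $D$, so they depend on the actions alone. Their flows are therefore commuting rotations of the torus. Hence $q_0$ is almost surely ergodic.

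Finally, every sequence of periods has a subsequence along which $\gamma_\ell\to\gamma$ almost surely, and Theorem~\ref{thm:moments} applies along it. The limit of the moments does not depend on the subsequence. This completes the proof of Theorem~\ref{thm:random}.\qed

\section{Final steps}\label{sec:final}

We now take $p_\ell=A$ and $0<\epsilon\leq1$. Part (a) of Theorem~\ref{thm:main} follows from Theorem~\ref{thm:random}, with $\mu_{\ell,\epsilon}$ the law of $q(0)$ under $\av{\,\cdot\,}$. This law is rotation invariant. Let $\gamma^\epsilon$, $u_m^\epsilon$ and $W^\epsilon$ be the limiting objects given by Theorems~\ref{thm:moments} and~\ref{thm:random}. They satisfy \eqref{eq:apriori} and \eqref{eq:uniform} with constants independent of $\epsilon$.

\subsection{The weak noise limit}

Let $X(k)=\sqrt{k^2+A^2}$, with a cut along $\Sigma_0=[-\ii A,\ii A]$ and $X\sim k$ at infinity. Then $\Im X$ is positive in $\D{C}^+\setminus\Sigma_0$ and tends to zero at $\Sigma_0\cup\D{R}$. Let $F_m$ be the $m$th Faber polynomial, that is, the real monic polynomial of degree $m$ for which
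\begin{equation}\label{eq:faber}
F_m(X(k))=k^m-\sum_{n\geq0}W^0_{mn}k^{-n-1}
\end{equation}
with some coefficients $W^0_{mn}$.

\begin{lemma}\label{lem:weak}
As $\epsilon\to0$, $W^\epsilon_{mn}\to W^0_{mn}$ for all $m,n\geq0$.
\end{lemma}

\begin{proof}
Near a point of $\D{C}^+\setminus\Sigma_0$, the matrix $U$ for $q=A$ is analytically conjugate to $-\ii X\sigma_3$. In the corresponding basis, the Riccati equation for the potential $A+\epsilon v_\infty$ reads
\[
r_x=2\ii Xr+\ord(\epsilon)(1+\abs{r}^2).
\]
For small $\epsilon$, the contraction argument of Lemma~\ref{lem:large} gives a solution of size $\ord(\epsilon)$ on the line, analytic in $k$. The associated solution of \eqref{eq:zs} grows at the rate $\Im X$ plus the real part of an analytic function of size $\ord(\epsilon)$. Hence, near any compact subset of $\D{C}^+\setminus\Sigma_0$, the function $\gamma^\epsilon$ is harmonic for small $\epsilon$ and tends uniformly to $\Im X$.

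By \eqref{eq:bvp}, $u_m^\epsilon$ is harmonic there too. Let $u^0$ be a locally uniform limit of $u_m^\epsilon$ in $\D{C}^+\setminus\Sigma_0$ along a subsequence. It is harmonic and satisfies \eqref{eq:apriori}. We claim that it tends to zero at $\Sigma_0$.

Let $B=\{k\in\D{C}^+:\abs{k}<2A\}$ and $\delta>0$. By \eqref{eq:apriori}, $\abs{u_m^\epsilon}\leq C\eta$ near $\partial B$. So $\abs{u_m^\epsilon}\leq\delta$ near the part of $\partial B$ where $C\eta<\delta$. The rest of $\partial B$ is a compact subset of $\D{C}^+\setminus\Sigma_0$, near which $\gamma^\epsilon$ is bounded below for small $\epsilon$. Thus there is $C_\delta$, independent of small $\epsilon$, such that
\begin{equation}\label{eq:compare}
\abs{u_m^\epsilon}\leq C_\delta\gamma^\epsilon+\delta
\end{equation}
near $\partial B$. The functions $f=\pm u_m^\epsilon-C_\delta\gamma^\epsilon$ satisfy $\Delta f=(f/\gamma^\epsilon)\Delta\gamma^\epsilon$. By Lemma~\ref{lem:kato}\,(b), their positive parts are subharmonic, so \eqref{eq:compare} holds throughout $B$. In the limit, $\abs{u^0}\leq C_\delta\Im X+\delta$ in $B\setminus\Sigma_0$. Since $\delta$ is arbitrary, the claim follows.

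The function $u^0-\Im F_m(X)$ is thus harmonic in $\D{C}^+\setminus\Sigma_0$ and tends to zero at $\Sigma_0\cup\D{R}\cup\{\infty\}$. So it vanishes, and $u_m^\epsilon\to\Im F_m(X)$. The uniform estimate \eqref{eq:uniform} now gives the convergence of the coefficients.
\end{proof}

\subsection{The Gaussian moments}

\begin{lemma}\label{lem:wick}
$\C{P}_r(W^0)=r!\,A^{2r}$ for all $r\geq1$.
\end{lemma}

\begin{proof}
By \eqref{eq:faber}, we can write
\[
\frac{F_{n+1}'(X(k))}{n+1}\,X'(k)=k^n+\sum_{m\geq0}c_{mn}k^{-m-1}.
\]
The product of this series with $F_m(X(k))$ is the derivative of a polynomial in $X(k)$, so it has zero residue. By \eqref{eq:faber}, this means that $c_{mn}=W^0_{mn}$. The polynomials $F_{n+1}'/(n+1)$ are monic of degree $n$. Hence the quotient of determinants in \eqref{eq:P} equals
\[
\prod_iX'(k_i)\prod_{i<j}\frac{X(k_i)-X(k_j)}{k_i-k_j}.
\]
Modulo terms divisible by some $k_i^{-2}$,
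\[
X'(k_i)\equiv1,\qquad\frac{X(k_i)-X(k_j)}{k_i-k_j}\equiv1-\frac{A^2}{2k_ik_j}.
\]
The coefficient of $k_1^{-1}\cdots k_{2r}^{-1}$ is therefore a sum over the pairings of $\{1,\dots,2r\}$, each of which contributes $(-A^2/2)^r$. So
\[
\C{P}_r(W^0)=(-4)^r\,\frac{(r!)^2}{(2r)!}\cdot\frac{(2r)!}{2^r\,r!}\Bigl(-\frac{A^2}{2}\Bigr)^r=r!\,A^{2r}.\qedhere
\]
\end{proof}

\subsection{Statistics of $q$}

By Theorem~\ref{thm:random}, $\int\abs{z}^{2r}\dd\mu_{\ell,\epsilon}\to\C{P}_r(W^\epsilon)$ in probability as $\ell\to\infty$. By Lemmas~\ref{lem:weak} and~\ref{lem:wick}, $\C{P}_r(W^\epsilon)\to r!\,A^{2r}$ as $\epsilon\to0$. These numbers are the moments of $\abs{z}^2$ under the Gaussian measure $\mu_G=(\pi A^2)^{-1}\eul^{-\abs{z}^2/A^2}\dd^2z$, which is determined by its moments.

Let $f$ and $\delta$ be as in Theorem~\ref{thm:main}\,(b). By the method of moments, there are $r_0$ and $\delta'>0$ with the following property: if $\mu$ is a rotation invariant probability measure with
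\[
\Bigl\lvert\int\abs{z}^{2r}\dd\mu-r!\,A^{2r}\Bigr\rvert\leq\delta',\qquad1\leq r\leq r_0,
\]
then $\abs{\int f\,\dd\mu-\int f\,\dd\mu_G}\leq\delta$. For every small enough $\epsilon$, the measure $\mu_{\ell,\epsilon}$ satisfies these inequalities with probability tending to $1$ as $\ell\to\infty$. This proves Theorem~\ref{thm:main}.\qed

\appendix
\section{Differences of subharmonic functions}\label{sec:app}

A bounded subharmonic function belongs to $H^1_{\mathrm{loc}}$. Every point is a Lebesgue point for it, by upper semicontinuity and the mean value inequality. Both properties pass to elements of $\C{D}$ and to Lipschitz functions of them. In particular, an identity between such functions which holds almost everywhere holds everywhere. The next lemma is classical; part (b) is a form of Kato's inequality (see \cite{BP04}).

\begin{lemma}\label{lem:kato}
Let $f,g\in\C{D}$.
\begin{enumerate}[\rm(a)]
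\item If $f=0$ on the set $\{g>0\}$, then the measure $\Delta f$ vanishes on this set.
\item If $\Delta f\geq0$ on the set $\{f>0\}$, then $f^+=\max(f,0)$ is subharmonic.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\leq\phi\in C_c^\infty(\D{C}^+)$ and $\chi_n=\min(1,ng^+)$. The mollifications of $\phi\chi_n$ converge in $H^1$, and boundedly at every point. Hence
\[
\int\phi\chi_n\,\dd(\Delta f)=-\int\chi_n\nabla\phi\cdot\nabla f\,\dd^2k-n\int_{\{0<g<1/n\}}\phi\,\nabla g\cdot\nabla f\,\dd^2k.
\]
In case (a), $\nabla f=0$ almost everywhere on $\{g>0\}$, so the right-hand side vanishes. Letting $n\to\infty$ gives the claim.

In case (b), take $g=f$. The left-hand side is nonnegative, and so is the last integral. Letting $n\to\infty$ gives $\int\nabla\phi\cdot\nabla f^+\,\dd^2k\leq0$.
\end{proof}

\end{document}
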